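# THE RANDOMIZED COMPLEXITY OF READ-ONCE FORMULAS AND THE SAKS–WIGDERSON EXPONENT

Claude

*Autonomous unpublished manuscript*

We study how many variables a randomized algorithm must read in order to evaluate a read-once formula of arbitrary shape. We show that if the formula has $n$ variables, then on some input the expected number is at least $n^{\alpha}$, where $\alpha=\log_2\frac{1+\sqrt{33}}4=0.7537\ldots$. This proves the conjecture of Saks and Wigderson (1986) for read-once formulas. The bound is sharp within a factor $2$ for every $n$. It extends to formulas with parity gates and, up to a factor $1-2\varepsilon$, to algorithms with error probability $\varepsilon$. The proof contracts the formula from the leaves to the root and follows an explicit superadditive function of the query costs.

## 1. Introduction.

**1.1. *A model of randomized evaluation.*** A *read-once formula* is a finite rooted tree whose leaves carry distinct Boolean variables and whose internal nodes carry gates AND, OR or XOR. Each gate has at least two arguments, and negations may be placed on any edge and at the output. We identify the formula with the function $f:\{0,1\}^n\to\{0,1\}$ that it computes, $n$ being the number of leaves. When XOR is not used, we speak of an *AND/OR formula*.

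A *decision tree* reads variables one at a time, each at most once, and then outputs a bit. Each choice may depend on the values already seen. A *randomized algorithm* is a probability distribution on decision trees. It has *error* $\varepsilon$ if, on every input, its output differs from $f$ with probability at most $\varepsilon$. Its *cost* is the maximum, over all inputs, of the expected number of variables read.

We denote by $R_\varepsilon(f)$ the least cost of an algorithm with error $\varepsilon$, and by $D(f)\le n$ the least cost of a single decision tree computing $f$. Set
$$
\lambda=\frac{1+\sqrt{33}}4=1.68614\ldots,\qquad \alpha=\log_2\lambda=0.75372\ldots.
$$

**THEOREM 1.** *Let $0\le\varepsilon<1/2$ and $n\geq1$.*

(i) *Every read-once formula $f$ with $n$ variables satisfies*
$$
R_\varepsilon(f)\ \ge\ (1-2\varepsilon)\,n^{\alpha}.
$$
*In particular, $R_0(f)\ge D(f)^\alpha$.*

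(ii) *Some AND/OR formula $f$ with $n$ variables satisfies $R_\varepsilon(f)\le 2(1-2\varepsilon)n^\alpha$.*

The new statement is (i). It makes no assumption on the depth, the degrees or the balance of the tree, nor on the order in which the algorithm visits the leaves. Assertion (ii) is classical.

*Related works.* The exponent $\alpha$ comes from the complete binary tree of NAND gates. Snir [10] observed that examining the two children of each node in random order evaluates this formula at sublinear cost. Saks and Wigderson [8] proved that the optimal cost has order $n^\alpha$, and Santha [9] extended their lower bound to algorithms with errors.

Saks and Wigderson conjectured that this example is extremal, that is, $R_0(f)=\Omega(D(f)^\alpha)$ for all $f$. For general Boolean functions this is false. Counterexamples were given by Ambainis et al. [2] and by Mukhopadhyay and Sanyal [6], building on Göös, Pitassi and Watson [3]. They are not read-once formulas. For read-once AND/OR formulas, the setting in which the question arose, the earlier results are as follows.

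- Heiman and Wigderson [5] proved $R_0(f)=\Omega(n^{0.51})$, which goes beyond the square-root relation between $R_0$ and $D$ valid for all Boolean functions.
- Heiman, Newman and Wigderson [4] proved $R_0(f)\ge n/2^{d}$ for formulas of depth $d$, also allowing threshold gates.
- Amano [1] showed that the read-once conjecture would follow from a statement about a real function. He checked an approximate form of that statement by computer and obtained $R_0(f)=\Omega(n^{0.99\alpha})=\Omega(n^{0.746})$. This is the best previous bound known to us.

Two parts of our argument come from this literature. The contraction of two sibling leaves into one, with costs depending on the value read, is due to Saks and Wigderson, and variants of it are used in [5, 9]. The plan of reducing the conjecture to an inequality for a real function is that of [1]. Our contribution is an explicit function for which the required inequality holds exactly, together with its proof.

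**1.2. *On the contraction of a gate.*** A *cost pair* is a pair $P=(x,y)$ of positive numbers. Reading a variable with this cost pair costs $x$ if its value is $0$, and $y$ if its value is $1$.

Let $P_1=(x_1,y_1)$ and $P_2=(x_2,y_2)$ be cost pairs. We say that $P=(x,y)$ is *admissible* for $(P_1,P_2)$ if there exist $s,t>0$ with $s+t=1$ such that
$$
\begin{gathered}
sy\le y_1,\qquad ty\le y_2,\\
sx\le sx_1+ty_1,\qquad tx\le tx_2+sy_2,\\
x\le sx_1+tx_2+\min(ty_1,sy_2).
\end{gathered}\tag{1}
$$
Lemma 5 below explains this definition. The AND of two variables with cost pairs $P_1,P_2$ can be replaced by one variable with cost pair $P$, and the evaluation problem does not become harder.

Let $\theta=1/\alpha-1=0.32674\ldots$, so that $\lambda^{1+\theta}=2$. On the cone $\mathcal C=\{(x,y):x,y>0,\ 1/2<x/y<2\}$, define
$$
\Phi(x,y)=\min\bigl\{\,y(2x-y)^\theta,\ x(2y-x)^\theta\,\bigr\}.\tag{2}
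$$
This function is symmetric and homogeneous of degree $1/\alpha$.

**THEOREM 2.** *For any $P_1,P_2\in\mathcal C$, there exists $P\in\mathcal C$, admissible for $(P_1,P_2)$, such that*
$$
\Phi(P)\ \ge\ \Phi(P_1)+\Phi(P_2).
$$

**1.3. *Comments, examples and applications.*** (1) A game tree whose internal nodes take minima or maxima becomes an AND/OR formula when its payoffs lie in $\{0,1\}$. So for every game tree with $n$ leaves, an algorithm that always finds the value must inspect at least $n^\alpha$ leaves in expectation, for some payoffs.

(2) The proof also covers unequal prices. If reading the $i$th variable costs $c_i>0$, then the cost of any algorithm with error $\varepsilon$ is at least
$$
(1-2\varepsilon)\Bigl(\sum_i c_i^{1/\alpha}\Bigr)^{\alpha}.
$$
This is the case $P_i=(c_i,c_i)$ of (15) below.

(3) Every AND/OR formula with $n$ variables has bounded-error quantum query complexity $Q(f)=O(\sqrt n)$ (Reichardt [7]). Theorem 1 therefore gives $R_{1/3}(f)=\Omega(Q(f)^{2\alpha})$ for every such formula, with $2\alpha=1.507\ldots$.

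(4) The form of $\Phi$ has a simple origin. For the natural choice of $P$ in (1), both $y$ and $y(2x-y)$ are additive. By Hölder's inequality, the first term in (2) is then superadditive at an AND gate. The second term plays the same role at an OR gate. The work lies in paying for the changes from one term to the other, and in handling the gates where the natural choice is not admissible.

For example, take $P_1=P_2=(2/\lambda,1)$. The natural choice is $P=(\lambda,2)$, which is $\lambda P_1$ with its coordinates exchanged. Thus $\Phi(P)=\Phi(P_1)+\Phi(P_2)$, and the two terms of (2) agree at all three points. This is the asymptotic regime of the complete NAND tree.

## 2. Proofs.

We start by comparing the two terms of (2). We then introduce a one-parameter family of cost pairs and prove Theorem 2, treating separately the gates where the natural choice is admissible and those where it is not. Algorithms appear only in the last two subsections.

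**2.1. *Prerequisite on an auxiliary function.*** Write $z_+=\max(z,0)$, and set
$$
\kappa=\lambda-1=0.68614\ldots,\qquad
\delta(u)=u^\theta-\frac{1+u}2\Bigl(\frac{3-u}2\Bigr)^{\theta}\quad(0<u<3).
$$
For $P=(x,y)\in\mathcal C$ and $w=2x-y$, we have $0<w/y<3$ and
$$
\Phi(P)=y\,w^\theta-E(P),\qquad\text{where }E(P)=y^{1+\theta}\,\delta(w/y)_+ .\tag{3}
$$

**LEMMA 3.** (i) *We have $\delta\le0$ on $(0,\kappa]\cup[1,2\kappa]$, and $\delta\ge0$ on $[\kappa,1]\cup[2\kappa,3)$.*

(ii) *For $u\in[\kappa,1]$ and $\nu=u-\kappa$,*
$$
\delta'(u)\ge-\frac1{100},\qquad \delta(u)\le\frac{1-u}{100},\qquad \delta(u)\le0.022\,\nu(1-3\nu).
$$

(iii) *On $[2\kappa,3)$, the function $\delta$ is convex and $\delta(u)\ge0.019\,(u-2\kappa)$.*

PROOF. The equation $2\lambda^2=\lambda+4$ gives
$$
1+\kappa=\lambda,\qquad 3-\kappa=2\lambda\kappa,\qquad 1+2\kappa=\frac4\lambda,\qquad 3-2\kappa=\frac{4\kappa}\lambda .
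$$
Together with $\lambda^{1+\theta}=2$, these identities show that $\delta(\kappa)=\delta(1)=\delta(2\kappa)=0$, and that
$$
\begin{aligned}
\delta'(\kappa)&=\kappa^{\theta-1}\Bigl(\theta+\frac{\theta}{2\lambda}-\frac\kappa\lambda\Bigr)=0.0215\ldots,\\
\delta'(2\kappa)&=(2\kappa)^{\theta-1}\Bigl(\theta+\frac{\theta\lambda}{2}-\frac{\kappa\lambda}2\Bigr)=0.0191\ldots.
\end{aligned}\tag{4}
$$
With $m=(3-u)/2$, we have $\delta(u)=u^\theta-2m^\theta+m^{1+\theta}$. Each of these three terms, taken with its sign, has positive third derivative in $u$. Hence $\delta'''>0$.

By the remainder formula for polynomial interpolation, $\delta(u)$ has the sign of $(u-\kappa)(u-1)(u-2\kappa)$. This proves (i).

Next, $\delta''(1)=\theta(3\theta-1)/4<0$, so $\delta$ is concave on $(0,1]$. Since $\delta'(1)=(3\theta-1)/2>-1/100$, the first two bounds in (ii) follow. For the third, Hermite interpolation at the nodes $\kappa,\kappa,1$ gives, for some $\zeta$,
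$$
\delta(u)=\delta'(\kappa)\,\nu\Bigl(1-\frac{\nu}{1-\kappa}\Bigr)+\frac{\delta'''(\zeta)}6\,\nu^2(u-1).
$$
The last term is nonpositive and $1-\kappa<1/3$, so (4) gives the bound.

Finally, $\delta''$ is increasing, and it vanishes somewhere in $(\kappa,2\kappa)$ by Rolle's theorem. So $\delta$ is convex on $[2\kappa,3)$, and (iii) follows from (4). □

We will also use the function
$$
\psi(\beta)=1-\theta+\theta\beta-\beta^\theta\qquad(\beta>0).
$$
It is nonnegative, and it decreases on $(0,1]$. We have $\psi(1)=\psi'(1)=0$, and $\psi''\ge\theta(1-\theta)>1/5$ on $(0,1]$. Therefore
$$
\psi(\beta)\ge(1-\beta)^2/10\qquad(0<\beta\le1).\tag{5}
$$
The remaining numerical facts that we need are
$$
\psi(0.59)>0.024,\qquad \kappa^\theta>0.88,\qquad 5^{-\theta}>0.59,\qquad \sup_{\beta>0}\,(\beta^\theta-0.9\beta)<0.412.\tag{6}
$$
The first three quantities are $0.0243\ldots$, $0.884\ldots$ and $0.591\ldots$. The supremum equals $(1-\theta)(\theta/0.9)^{\theta/(1-\theta)}=0.4117\ldots$.

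**2.2. *A family of cost pairs.*** Fix $P_1,P_2\in\mathcal C$, and write $w_i=2x_i-y_i$ and $E_i=E(P_i)$. In proving Theorem 2 we may assume that
$$
x_i\le1.51\,y_i,\qquad\text{that is,}\qquad w_i\le2.02\,y_i\qquad(i=1,2).\tag{7}
$$
Indeed, if $x\ge1.51y$, then $\Phi(x,y)=x(2y-x)^\theta$ by Lemma 3(i). This expression decreases in $x$ on that range, because $2/(1+\theta)<1.51$. So lowering a larger $x_i$ to $1.51y_i$ increases $\Phi(P_i)$, and it can only make the conditions (1) more restrictive.

For $0<\tau\le y_2$, define $P(\tau)=(x,y)$ by
$$
y=y_1+\tau,\qquad s=\frac{y_1}y,\qquad t=\frac\tau y,\qquad x=sx_1+t(x_2+y_1).\tag{8}
$$
The natural choice mentioned in Section 1.3 is $\tau=y_2$.

**LEMMA 4.** *The pair $P(\tau)$ is admissible provided that*
$$
x_2\le x_1+\tau\qquad\text{and}\qquad \tau(x-x_2)\le y_1y_2.\tag{9}
$$
*Moreover, $w=2x-y$ satisfies*
$$
yw=y_1w_1+\tau(2x_2-\tau).\tag{10}
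$$

PROOF. The first line of (1) holds because $sy=y_1$ and $ty=\tau\le y_2$. The third holds with equality, because $ty_1=s\tau\le sy_2$.

The first inequality on the second line reads $x-x_1\le\tau$. As $x-x_1=t(x_2+y_1-x_1)$ and $\tau=t(y_1+\tau)$, it is equivalent to $x_2\le x_1+\tau$. The other inequality reads $t(x-x_2)\le sy_2$, which is the second condition in (9).

Identity (10) follows by expanding $2xy-y^2$. □

For $P=P(\tau)$, put
$$
S=y\,w^\theta-y_1w_1^\theta-y_2w_2^\theta .
$$
By (3), the inequality of Theorem 2 is equivalent to
$$
E(P)\le S+E_1+E_2.\tag{11}
$$

**2.3. *Proof of Theorem 2 when the natural choice is admissible.*** In this subsection we assume that
$$
x_1\le x_2+y_1\qquad\text{and}\qquad x_2\le x_1+y_2,
$$
and we take $\tau=y_2$. By (8), $x\le x_2+y_1$, so (9) holds.

By homogeneity and symmetry, we may suppose that $y=1$ and $y_1=s\ge t=y_2$. Then (10) reads $w=sw_1+tw_2$, and consequently
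$$
S=w^\theta\bigl(s\,\psi(w_1/w)+t\,\psi(w_2/w)\bigr)\ \ge\ t\,w^\theta\,\psi(w_2/w)\ \ge\ 0.\tag{12}
$$

We first check that $0<w<2\kappa$, which shows in particular that $P\in\mathcal C$. If $t\le1/3$, then $x\le x_2+s$ and (7) give $w\le w_2+s\le1+1.02t\le1.34$. If $t\ge1/3$, then (7) gives $w\le2.02(s^2+t^2)<1.34$. In both cases $w<2\kappa$.

By Lemma 3(i), $E(P)=0$ unless $\kappa<w<1$, and when $E(P)=0$ inequality (11) follows from (12). We therefore assume that $\kappa<w<1$, so that $E(P)=\delta(w)$.

*The case $t\le1/5$.* By (7), $w_2/w\le2.02/(5\kappa)<0.59$. Thus (12) and (6) give
$$
S\ge0.88\cdot0.024\,t\ge t/50.
$$
Since $w_2<w$, we have $w_1>w$. Put $v=\min(w_1/s,1)$, which belongs to $[w,1]$. Then
$$
E_1\ge s^{1+\theta}\delta(v)\ge(1-2t)\delta(v).
$$
Also $w\ge sw_1\ge s^2v$, so $v-w\le2tv$. By Lemma 3(ii),
$$
\delta(w)-E_1\le\frac{v-w}{100}+2t\,\delta(v)\le\frac{2tv}{100}+\frac{2t(1-v)}{100}=\frac t{50}.
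$$
This proves (11).

*The case $1/5\le t\le1/2$.* Put
$$
\rho=0.011,\qquad \nu=w-\kappa,\qquad \eta=s-t,\qquad \Delta=w_1-w_2,\qquad e_i=w_i-2\kappa y_i .
$$
Since $w_1=w+t\Delta$ and $w_2=w-s\Delta$, we have
$$
e_1=\nu-\kappa\eta+t\Delta,\qquad e_2=\nu+\kappa\eta-s\Delta .
$$
Lemma 3(iii), the bound $y_i\ge1/5$ and (6) give $E_i\ge0.019\,y_i^\theta(e_i)_+\ge\rho(e_i)_+$. As $0\le\eta\le1$, it follows that
$$
E_1+E_2\ge\rho\bigl((1-\eta)e_1+e_2\bigr)=\rho\bigl(2\nu-\eta\nu+\kappa\eta^2-(1+t)\eta\Delta\bigr).
$$

We claim that $S\ge\rho\Delta_+^2$. For $\Delta\le0$ this is contained in (12). For $\Delta>0$ we have $w_2/w=1-s\Delta/w<1$, so (12) and (5) give
$$
S\ge\frac{ts^2w^{\theta-2}}{10}\,\Delta^2\ge\frac{\Delta^2}{80}\ge\rho\Delta^2 .
$$
Here we used $w<1$, and $t(1-t)^2\ge1/8$ on $[1/5,1/2]$.

Finally, $\delta(w)\le\rho(2\nu-6\nu^2)$ by Lemma 3(ii). Combining the three bounds and completing two squares, we obtain
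$$
\frac{S+E_1+E_2-\delta(w)}\rho\ \ge\ (6\nu^2-\eta\nu)+\kappa\eta^2+\Bigl(\Delta_+^2-\frac32\eta\Delta_+\Bigr)\ \ge\ \Bigl(\kappa-\frac1{24}-\frac9{16}\Bigr)\eta^2 .
$$
The right-hand side is nonnegative, and (11) follows.

**2.4. *Proof of Theorem 2 in the remaining case.*** After exchanging the indices if necessary, we now have $x_1>x_2+y_1$. By homogeneity, take $y_1=1$.

For any $\tau$, the number $x$ in (8) lies strictly between $1+x_2$ and $x_1$. So the continuous function $\tau\mapsto\tau(x-x_2)$ tends to $0$ as $\tau\to0$, and exceeds $y_2$ at $\tau=y_2$. We choose $\tau\in(0,y_2)$ at which it equals $y_2$. Then (9) holds, and $P=P(\tau)$ is admissible.

Put $z=x-x_2$ and $w'=2x_2-\tau$. We have
$$
z>1,\qquad y_2=\tau z,\qquad w'>w_2>0,\qquad w=2z-1+w'>1 .
$$
By (10), $w_1-w=\tau(w-w')>0$. In particular, $u=w/y$ satisfies $0<u<w_1\le2.02$, so $P\in\mathcal C$.

*A lower bound on $S$.* Let $\beta=w_2/w\in(0,1)$. By concavity,
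$$
w_1^\theta\le w^\theta+\theta w^{\theta-1}\tau(w-w')\le w^\theta+\tau w^\theta\,\theta(1-\beta).
$$
Since $S=(1+\tau)w^\theta-w_1^\theta-\tau z\,w^\theta\beta^\theta$, we obtain from (6) that
$$
\frac{S}{\tau w^\theta}\ \ge\ 1-\theta+\theta\beta-z\beta^\theta\ \ge\ 0.673+0.326\beta-z\,(0.412+0.9\beta).\tag{13}
$$

We next bound $z$. From $w>2z-1+w_2$ we get $w_2>\beta(2z-1)/(1-\beta)$. Suppose that $x_2\ge kw_2$ for some $k\in[1/2,1]$. Then $z+kw_2\le x<1.51$, and therefore
$$
z\le\frac{1.51-(1.51-k)\beta}{1+(2k-1)\beta}.\tag{14}
$$

By (7), $w_2\le(2-1/1.51)x_2$, so the value $k=0.74$ is always allowed. The polynomial
$$
\begin{aligned}
&(1+0.48\beta)(0.673+0.326\beta)-(1.51-0.77\beta)(0.412+0.9\beta)\\
&\qquad=0.05088-0.39272\,\beta+0.84948\,\beta^2
\end{aligned}
$$
has negative discriminant, so it is positive. By (13) and (14), we always have $S\ge0$.

If $x_2\le y_2$, then $w_2\le x_2$, and we may take $k=1$. The polynomial
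$$
\begin{aligned}
&(1+\beta)(0.653+0.326\beta)-(1.51-0.51\beta)(0.412+0.9\beta)\\
&\qquad=0.03088-0.16988\,\beta+0.785\,\beta^2
\end{aligned}
$$
also has negative discriminant. Hence $S\ge\tau w^\theta/50$ whenever $x_2\le y_2$.

*An upper bound on $E(P)$.* If $E(P)=0$, then (11) follows from $S\ge0$. By Lemma 3(i), two ranges of $u$ remain.

Suppose first that $\kappa<u<1$. Then $1+x_2<x<y=1+\tau$, so $x_2<\tau<y_2$. We also have $y-w<\tau$ and $y<2w$. Lemma 3(ii) gives
$$
E(P)\le\frac{y^{1+\theta}(1-u)}{100}=\frac{y^\theta(y-w)}{100}\le\frac{\tau w^\theta}{50}\le S .
$$

Suppose now that $u>2\kappa$. Since $2\kappa<u<w_1$, convexity gives
$$
\delta(u)\le\delta(w_1)\,\frac{u-2\kappa}{w_1-2\kappa}.
$$
Using $y>1$, $yu<w_1$ and $w_1\le2.02<4\kappa$, we find
$$
y^{1+\theta}(u-2\kappa)\le y(w_1-2\kappa y)=w_1-2\kappa+(y-1)\bigl(w_1-2\kappa(y+1)\bigr)\le w_1-2\kappa .
$$
Thus $E(P)\le\delta(w_1)=E_1$.

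In both ranges (11) holds. This completes the proof of Theorem 2. □

**2.5. *Contraction of two leaves.*** Suppose that the variables of $f$ carry cost pairs $P_1,\dots,P_n$. We define $R_\varepsilon(f;P_1,\dots,P_n)$ like $R_\varepsilon(f)$, with the number of variables read replaced by their total cost. The next lemma is a form of the contraction argument of [8], and we include its proof.

**LEMMA 5.** *Let $\gamma:\{0,1\}^2\to\{0,1\}$ satisfy $\gamma(v,1)=\gamma(1,v)=v$, and let*
$$
f(X_1,X_2,\xi)=f'(\gamma(X_1,X_2),\xi),\qquad \xi\in\{0,1\}^{n-2}.
$$
*If $P=(x,y)$ is admissible for $(P_1,P_2)$, then*
$$
R_\varepsilon(f';P,P_3,\dots,P_n)\le R_\varepsilon(f;P_1,P_2,P_3,\dots,P_n).
$$

PROOF. Let $s,t$ be as in (1), and let $\mathcal A$ be an algorithm for $f$ with error $\varepsilon$. We build an algorithm $\mathcal A'$ for $f'$. On input $(v,\xi)$, it draws $J\in\{1,2\}$ with probabilities $s,t$. It then runs $\mathcal A$ with $X_J=v$ and $X_{3-J}=1$, reading $v$ only when $\mathcal A$ asks for $X_J$. On the simulated input, $f$ equals $f'(v,\xi)$, so $\mathcal A'$ has error $\varepsilon$.

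Both algorithms pay the same amount for the variables in $\xi$. Fix $\xi$ and one decision tree of $\mathcal A$. We compare, on average over $J$, the amount paid by $\mathcal A'$ for $v$ with the amount paid by $\mathcal A$ for $X_1,X_2$.

Call the run on $(1,1,\xi)$ the *reference run*. The simulated run agrees with it until $X_J$ is read. In particular, $v$ is read if and only if the reference run reads $X_J$. This gives the following table. In each cell, the first entry is the mean amount paid by $\mathcal A'$, and the second is a lower bound on the mean amount paid by $\mathcal A$.

| The reference run reads | $v=1$ | $v=0$ |
|---|---|---|
| neither variable | $0$ ; $0$ | $0$ ; $0$ |
| $X_1$ only | $sy$ ; $y_1$ | $sx$ ; $sx_1+ty_1$ |
| $X_2$ only | $ty$ ; $y_2$ | $tx$ ; $tx_2+sy_2$ |
| $X_1$, and later $X_2$ | $y$ ; $y_1+y_2$ | $x$ ; $sx_1+t(y_1+x_2)$ |
| $X_2$, and later $X_1$ | $y$ ; $y_1+y_2$ | $x$ ; $tx_2+s(y_2+x_1)$ |

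By (1), the first entry never exceeds the second. Now average over the decision trees of $\mathcal A$. The expected cost of $\mathcal A'$ on $(v,\xi)$ is at most a convex combination of the expected costs of $\mathcal A$ on $(v,1,\xi)$ and $(1,v,\xi)$. The lemma follows. □

**2.6. *Proof of Theorem 1.*** (i) By associativity, we may assume that every gate has two arguments. We prove by induction on $n$ that, for all $P_1,\dots,P_n\in\mathcal C$,
$$
R_\varepsilon(f;P_1,\dots,P_n)\ \ge\ (1-2\varepsilon)\Bigl(\sum_{i=1}^n\Phi(P_i)\Bigr)^{\alpha}.\tag{15}
$$
Assertion (i) is the case $P_i=(1,1)$.

Let $n=1$ and $P_1=(x,y)$. The probability $\pi$ that an algorithm does not read the variable is the same on both inputs. A decision tree that reads nothing is wrong on one of the two inputs, so $\pi\le2\varepsilon$. The cost is thus at least $(1-2\varepsilon)\max(x,y)$. By (2), $\Phi(x,y)\le\max(x,y)^{1/\alpha}$, and (15) follows.

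Let $n\ge2$, and choose a gate whose two children are leaves, say $X_1$ and $X_2$. Negating a variable while exchanging the coordinates of its cost pair changes neither side of (15), because $\mathcal C$ and $\Phi$ are symmetric. After such negations we can write
$$
f=f'(\gamma(X_1,X_2),\xi),
$$
where $f'$ is a read-once formula with $n-1$ variables and $\gamma$ is either AND or the negation of XOR. Both gates satisfy the hypothesis of Lemma 5.

Take $P$ as in Theorem 2. Lemma 5 and the induction hypothesis give
$$
R_\varepsilon(f;P_1,\dots,P_n)\ge(1-2\varepsilon)\Bigl(\Phi(P)+\sum_{i\ge3}\Phi(P_i)\Bigr)^\alpha .
$$
Since $\Phi(P)\ge\Phi(P_1)+\Phi(P_2)$, this proves (15).

(ii) We recall the argument of [8, 10]. In the complete binary NAND tree of depth $h$, evaluate a uniformly chosen child of the root recursively, and evaluate the other child only if the first has value $1$. Let $a_h$ and $b_h$ be the largest expected costs over the inputs of value $0$ and $1$, respectively. Then $a_0=b_0=1$, and
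$$
a_h\le2b_{h-1},\qquad b_h\le a_{h-1}+b_{h-1}/2 .
$$
Since $\lambda^2=2+\lambda/2$, induction gives $a_h\le2\lambda^{h-1}$ and $b_h\le\lambda^h$.

The case $n=1$ is immediate. For $n\ge2$, choose $h$ with $2^{h-1}<n\le2^h$, and set one argument to $1$ in $2^h-n$ of the bottom gates. The result is an AND/OR formula $f$ with $n$ variables, and $R_0(f)\le2\lambda^{h-1}<2n^\alpha$.

Finally, to obtain error $\varepsilon$, output a uniform bit with probability $2\varepsilon$ and run the above algorithm otherwise. This multiplies the cost by $1-2\varepsilon$. □
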